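\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Mod}{{\mathcal M}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fa}{{\mathfrak a}}

\DeclareMathOperator{\Dol}{Dol}
\DeclareMathOperator{\Betti}{B}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\GL}{GL}
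\DeclareMathOperator{\dv}{div}

\newtheorem{lem}{Lemma}
\newtheorem{theorem}{Theorem}

\title[Finiteness of topological types of character varieties]{Finiteness of topological types of character varieties via integrable systems of Painlev\'e type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the normalized irreducible components of character varieties of smooth projective varieties have finitely many homeomorphism types in each dimension, uniformly in the variety and in the reductive group.
We deduce this from a boundedness theorem for a class of algebraic integrable systems that contains the Painlev\'e moduli spaces.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}\label{sec:Intro}

This paper is about the topology of the moduli spaces of non-abelian Hodge theory in a fixed dimension.
The Painlev\'e spaces, which are surfaces, come in a short list. N\'emethi and Szab\'o~\cite{NS} go through this list and recover the topology at infinity of each character variety from the divisor at infinity of the corresponding Hitchin system.
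We use the divisor at infinity to show that lists of this kind are finite in every dimension.

Let $X$ be a connected smooth complex projective variety of positive dimension, and let $G$ be a complex reductive group.
Let $\Mod_{\Betti}(X,G)=\mathrm{Hom}(\pi_1(X),G)/\!/G$ be the character variety, and let $\Mod_{\Dol}(X,G)$ be the moduli space of semistable $G$-Higgs bundles with vanishing rational Chern classes. Both are taken with their reduced structures.
Non-abelian Hodge theory~\cite{Hit,Sim94} gives a homeomorphism between them, functorial in $X$ and $G$.
We thus have one topological space $\Mod(X,G)$ with two algebraic structures, on which $\C^*$ acts by scaling the Higgs field.

A \emph{Hodge subset} of $\Mod(X,G)$ is a $\C^*$-invariant subset that is Zariski closed in both structures. An irreducible one is a \emph{Hodge subvariety}.
Every irreducible component of $\Mod_{\Betti}(X,G)$ is a Hodge subvariety, and Hodge subvarieties have even dimension (Section~\ref{subsec:Hodge}).

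\begin{theorem}\label{thm:char}
For every $n$ there is a finite list of topological spaces with the following property.
For all $X$ and $G$, the normalization of every $2n$-dimensional Hodge subvariety of $\Mod_{\Betti}(X,G)$ is homeomorphic to a space in the list.
In particular, this holds for every $2n$-dimensional irreducible component of $\Mod_{\Betti}(X,G)$.
\end{theorem}

The proof takes place on the Dolbeault side, and most of it makes no reference to $X$ or $G$.
All varieties and families below are quasi-projective over $\C$.
A \emph{symplectic variety}~\cite{Bea} is a normal variety $M$ with a closed non-degenerate $2$-form $\sigma$ on $M_{\reg}$ that extends to a regular form on a resolution $\widetilde M$.
We take $\widetilde M\to M$ to be an isomorphism over $M_{\reg}$.
An \emph{integrable system of rank $n$} is a symplectic variety of dimension $2n$ with a surjective projective morphism
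$$
 h:M\to B
$$
to a normal affine variety, whose fibers are connected and whose general fiber is Lagrangian.
It is \emph{conical} if $\C^*$ acts on $M$ so that $\sigma$ has weight $k>0$ and $\OO(B)$ is non-negatively graded, with only the constants in degree $0$.

\begin{theorem}\label{thm:conical}
The total spaces of conical integrable systems of rank $n$ have finitely many homeomorphism types.
\end{theorem}

We say that an integrable system is \emph{of Painlev\'e type} if $h$ extends to a morphism $\bar h:\overline M\to\overline B$ of normal projective varieties, and there is an ample effective $\Q$-divisor $H$ with support $\overline B\setminus B$, such that the reduced divisor $Z=\overline M\setminus M$ satisfies:
\begin{itemize}
\item[(P1)] the pair $(\overline M,Z)$ is log canonical;
\item[(P2)] the coefficient $k$ in $\bar h^*H$ of each component of $Z$ is an integer, and at the generic point of this component, with local equation $z$, the form $z^k\sigma$ is a non-degenerate section of $\Omega^2(\log Z)$.
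\end{itemize}
All conical systems are of Painlev\'e type. So are the Dolbeault spaces of all the Painlev\'e equations, although in general they have no $\C^*$-action. These surfaces also satisfy the condition
\begin{equation}\label{eq:star}
 H^1(\widetilde M,\Q)=0,\qquad H^2(\widetilde M,\Q)\text{ is spanned by classes of divisors.}\tag{$*$}
\end{equation}
A collection of varieties, or of finite diagrams of varieties, is \emph{bounded} if its members all occur as fibers of finitely many algebraic families.

\begin{theorem}\label{thm:bounded}
The integrable systems $h:M\to B$ of Painlev\'e type and rank $n$ that satisfy~\eqref{eq:star} form a bounded collection.
In particular, those with smooth total space have finitely many diffeomorphism types.
\end{theorem}

No section, polarization type or smoothness of $B$ is assumed in these statements.

For $G=\GL_1$, Hodge subvarieties are translates of subtori, by the work of Arapura~\cite{Ara} and Simpson~\cite{Sim93}. Theorem~\ref{thm:char} is a non-abelian counterpart of this fact.
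Nothing like it holds for arbitrary finitely generated groups, whose character varieties realize every affine variety over $\Q$, up to one point~\cite{Rap}.
For connections on $\PP^1$, Oshima~\cite{Osh} in the Fuchsian case and Hiroe and Oshima~\cite{HO} in the unramified irregular case showed that there are finitely many fundamental spectral types in each dimension. Their proofs use Kac--Moody root systems.
We know of no earlier result that is uniform in $X$ and $G$.
The Geometric $P=W$ conjecture, which motivated~\cite{NS}, has recently been proved in a corrected form for reductive groups on curves by Huang and Su~\cite{HS}. We do not use it.
Integrable subsystems of Hitchin systems also appear in~\cite{Inv}.

The closest precedent for Theorem~\ref{thm:bounded} is the work of Engel, Filipazzi, Greer, Mauri and Svaldi~\cite{EFGMS} on compact fibered $K$-trivial varieties.
We follow their order of steps: base, abelian scheme, torsor, minimal model. We also take from them the use of Zarhin's trick and the recovery of a polarization from the monodromy.
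The treatment of torsors goes back to Dolgachev and Gross~\cite{DG}, and the last step uses ideas from the relative cone conjecture~\cite{FHS,Li}.
What is specific to the open case is the control of the divisor at infinity, which we obtain from the special K\"ahler metric on $B$.
The observation that monodromy restricts the weights of a conical system is due to Caorsi and Cecotti~\cite{CC} and Argyres and Martone~\cite{AM}.

\section{Structure of the spaces}\label{sec:structure}

In this section we show that conical systems are of Painlev\'e type and that normalized Hodge subvarieties are conical systems. From now on $n\geq1$.

\subsection{Integrable systems}\label{subsec:systems}

A symplectic variety has canonical singularities. For a $1$-form $\eta$, let $\xi_\eta$ be the vector field with $\iota_{\xi_\eta}\sigma=\eta$.
On a normal variety, a vector field that is regular in codimension one is a derivation of the structure sheaf.

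The general fiber $F$ of an integrable system has canonical singularities and trivial canonical class. It is therefore not uniruled, and $\Aut^0(F)$ is an abelian variety.
The fields $\xi_{df}$ with $f\in\OO(B)$ show that this group has an open orbit. Hence $F$ is an abelian variety.

A finite cover of normal varieties is \emph{quasi-\'etale} if it is \'etale in codimension one.
A quasi-\'etale cover of a conical system is again conical: the action lifts to a finite cover of $\C^*$, and the base is given by Stein factorization.
The quotient of a conical system by a finite group that preserves $\sigma$ and commutes with $\C^*$ is conical as well, by \cite[Proposition~2.4]{Bea}.

The Painlev\'e Dolbeault spaces have the form $M=E(1)\setminus F_\infty$, where $E(1)$ is a rational elliptic surface and $F_\infty$ is a fiber of type $D_j^{(1)}$ or $E_j^{(1)}$; see \cite[Table~1]{NS}. Here $\dv\sigma=-F_\infty$.
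Let $m$ be the largest multiplicity in $F_\infty$. Contract the components of smaller multiplicity to obtain $\overline M$, and put $H=(1-\frac1m)\cdot\infty$.
Then (P2) holds with $k=m-1$, and (P1) holds because $K_{\overline M}+Z$ pulls back to $K_{E(1)}+\frac1mF_\infty$.
Condition~\eqref{eq:star} holds because $F_\infty$ is a tree of rational curves with independent classes.

\begin{lem}\label{lem:compactification}
A conical system is of Painlev\'e type, with
\begin{equation}\label{eq:volume}
 (H^n)=\lim_{m\to\infty} n!\,m^{-n}\dim\OO(B)_{\leq km}.
\end{equation}
If its smooth projective models are rationally connected, then it satisfies~\eqref{eq:star}.
\end{lem}

\begin{proof}
We use the compactification of~\cite{Hau}. We may assume that the action is effective.
Let $\C^*$ act on a coordinate $z$ with weight $1$, and put
$$
 \overline M=\big((M\times\C)\setminus(h^{-1}(0)\times0)\big)/\C^*,\qquad \overline B=\Proj\OO(B)[z],\qquad H=k\dv(z).
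$$
Here $\dv(z)$ is an ample $\Q$-Cartier divisor, which gives~\eqref{eq:volume}.
A power of an ample line bundle on $M$ can be linearized, so $\overline M$ is projective over $\overline B$.
The action has finite stabilizers and is free in codimension one, and $(M\times\C,M\times0)$ is log canonical. This gives (P1).

Let $\lambda$ be the contraction of $\sigma/k$ with the generator of the action, so that $d\lambda=\sigma$.
The identification of $\{z\neq0\}$ with $M$ is $[x,z]\mapsto z^{-1}x$. It pulls $\sigma$ back to
$$
 d(z^{-k}\lambda)=z^{-k}\Big(\sigma-k\frac{dz}z\wedge\lambda\Big).
$$
Since $\lambda\wedge\sigma^{n-1}$ is a volume form on any hypersurface transverse to the orbits, (P2) follows.

Finally, an equivariant resolution $\widetilde M$ is smooth and has the same cohomology as its compact fiber over $0\in B$.
Its cohomology is thus pure, and so is a quotient of the cohomology of a smooth compactification. This proves the last assertion.
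\end{proof}

\subsection{Hodge subvarieties}\label{subsec:Hodge}

A closed subset of topological codimension at least two does not locally disconnect a manifold. Hence a homeomorphism of complex varieties preserves irreducible components and local branches, and lifts to the normalizations.
In particular, the components of a Hodge subset are the same for both structures and are Hodge subvarieties.
The normalization $S^\nu$ of a Hodge subvariety is again one topological space with two algebraic structures.

Let $C$ be a curve of genus at least $2$ and let $G'=\prod_i\GL_{r_i}$.
The locus $\Mod^s\subset\Mod(C,G')$ of tuples of irreducible representations is smooth, and its complement is a Hodge subset.
It carries Hitchin's real analytic hyperk\"ahler metric~\cite{Hit}, whose complex structures $I$ and $J$ are the Dolbeault and the Betti one.
The $I$-holomorphic symplectic form $\sigma$ is algebraic of weight $1$, and it makes $\Mod_{\Dol}(C,G')$ a symplectic variety~\cite{Tir}.
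The next lemma is a case of Verbitsky's desingularization theorem~\cite{Vb}.

\begin{lem}\label{lem:branches}
If $S\subset\Mod(C,G')$ is a Hodge subvariety, then all local branches of $S\cap\Mod^s$ are hyperk\"ahler submanifolds.
\end{lem}

\begin{proof}
Let $W\subset\Mod^s$ be a small convex ball, and let $y\in S\cap W$ be smooth for both structures.
Near $y$ the second fundamental form of $S$ is complex bilinear for both $I$ and $J$. Since $IJ=-JI$, it vanishes.
The geodesics in $W$ that are tangent to $S$ at $y$ sweep out a closed connected real analytic submanifold of $W$, which agrees with $S$ near $y$.
By analytic continuation it is complex for $I$ and $J$ and is contained in $S$.
So it is the component of $S\cap W$ through $y$. Every component contains such a point $y$.
\end{proof}

\begin{lem}\label{lem:Hodge}
Every Hodge subvariety $S\subset\Mod(X,G)$ has even dimension, and $S^\nu$ with its Dolbeault structure is a conical integrable system.
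\end{lem}

\begin{proof}
Embed $G$ in $\GL_r$, and choose a smooth complete intersection curve $C\subset X\times\PP^1$ of genus at least $2$. Then $\pi_1(C)\to\pi_1(X)$ is surjective.
The map $\Mod(X,G)\to\Mod(C,\GL_r)$ is $\C^*$-equivariant and algebraic for both structures. It is finite on the Betti side \cite[Section~9]{Sim94}, hence on both sides.
The image $S_1$ of $S$ is thus a Hodge subvariety.

A general point of $S_1$ is a sum $\bigoplus E_i^{\oplus m_i}$, with distinct irreducible $E_i$ of ranks $r_i$.
The corresponding map $\Mod(C,G')\to\Mod(C,\GL_r)$ is finite. Let $S_2$ be a component of the preimage of $S_1$ that dominates $S_1$.
The fiber over a general point of $S_1$ consists of reorderings of $(E_i)$. So $S_2$ meets $\Mod^s$, and $S_1^\nu$ is the quotient of $S_2^\nu$ by a group of permutations of the factors.
By Lemma~\ref{lem:branches}, $\dim S=\dim S_2$ is even. It follows that a proper Hodge subset of any Hodge subvariety has codimension at least two.

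The branch locus of $S^\nu\to S_1^\nu$ is the set of points with fewer preimages than the degree. It is Zariski closed in both structures, so its image in $S_1$ is a proper Hodge subset.
Thus $S^\nu\to S_1^\nu$ is quasi-\'etale. By Section~\ref{subsec:systems}, it remains to show that $M=S_2^\nu$ is conical.

The preimage of $\Mod^s$ in $M$ has complement of codimension at least two. By Lemma~\ref{lem:branches} it is smooth, and $\sigma$ is non-degenerate on it.
The form extends to a resolution of $M$ because it extends to a resolution of $\Mod_{\Dol}(C,G')$. So $M$ is symplectic.
Let $h:M\to B$ be the Stein factorization of the Hitchin map, which is proper. The ring $\OO(B)$ is graded as required.
On an equivariant resolution, $\sigma$ is the differential of a regular $1$-form. Regular forms on a smooth projective fiber are closed, so the general fiber of $h$ is isotropic.

To see that it is coisotropic, let $f$ be a linear coordinate of $\mathrm{tr}\,\theta_i^a$, where $\theta_i$ is the $i$th Higgs field. Let $x\in M$ lie over $\Mod^s$.
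In the harmonic metric, a Higgs field is bounded by a constant times $1+\sup|\text{eigenvalues}|$; see \cite[Proposition~2.1]{Moc}.
So $\sup|\theta_i|=O(s)$ at the point $s\cdot x$ as $s\to\infty$.
The derivative of $\mathrm{tr}\,\theta_i^a$ is $a\,\mathrm{tr}(\theta_i^{a-1}\dot\theta_i)$, and Hitchin's metric is the $L^2$ metric. Therefore $|df|=O(s^{a-1})$ at $s\cdot x$.
If $f'$ is another such function, of weight $a'$, then the Poisson bracket on the hyperk\"ahler submanifold satisfies
$$
 s^{a+a'-1}\{f,f'\}(x)=\{f,f'\}(s\cdot x)=O(s^{a+a'-2}).
$$
Hence $\{f,f'\}=0$.
\end{proof}

\section{The special K\"ahler metric}\label{sec:metric}

In this section and the next, $h:M\to B$ is a system of Painlev\'e type of rank $n$.
Let $N$ be the least common multiple of the orders of all roots of unity of degree at most $2n$ over $\Q$.

Let $U_0\subset B_{\reg}$ be a dense open set over which $h$ is smooth.
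Over $U_0$, the variety $M$ is a torsor under an abelian scheme $P$, and $\eta\mapsto\xi_\eta$ identifies $T^*U_0$ with $\mathrm{Lie}\,P$.
Dually, $v\mapsto\iota_v\sigma$ identifies $TU_0$ with the Hodge bundle $\E=h_*\Omega^1_{M/B}$.

Fix a projective embedding of $\overline M$, with Fubini--Study form $\omega$.
On each smooth fiber, average $\omega$ over translations, and let $\|\eta\|$ be the length of $\xi_\eta$ in the resulting flat metric.
The dual norm on $TU_0$ is the special K\"ahler metric. Up to a constant factor it is the Hodge metric of $\E$. We need two standard properties of Hodge metrics~\cite{Sch,Ste}.
\begin{itemize}
\item[(H1)] The bundle $\E$ is Griffiths semipositive. Hence $\log\|u\|$ is plurisubharmonic for every local section $u$ of a tensor power of $T^*U_0$.
\item[(H2)] Let $D=\{z_1=0\}$ be a prime divisor on a smooth birational model of $B$, and let $u\neq0$ be a rational section of $\E$ or of $\det\E$. Near a general point of $D$,
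$$
 \log\|u\|=e(u)\log|z_1|+O\big(\log\big|\log|z_1|\big|\big)\qquad\text{with }e(u)\in\tfrac1N\Z.
$$
We have $e(u)\geq0$ if, after a base change, $u$ is a relative logarithmic form on a normal crossing model of the family.
\end{itemize}
The denominator $N$ appears because the $N$th power of the local monodromy is unipotent.

\begin{lem}\label{lem:estimates}
\begin{itemize}
\item[(a)] Let $W\subset\overline B$ be an affine open set on which $\ell H=\dv(g)$. Let $\eta$ be either $dg/g$ or the differential of a regular function on $W$. Then $\|\eta\|=O(|g|^{1/\ell})$ near every point of $W$.
\item[(b)] The pullback of $NH$ to any resolution of $\overline B$ is an integral divisor.
\item[(c)] If a prime divisor $E\subset M$ dominates a prime divisor $D\subset B$, then its multiplicity $m$ in $h^*D$ is at most $N$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $\widehat M$ be the normalization of $\bar h^{-1}(W)$ in the field obtained by adjoining $t=g^{1/\ell}$, and let $\widehat Z$ be the preimage of $Z$.
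This cover is quasi-\'etale because $\bar h^*H$ is integral. So $(\widehat M,\widehat Z)$ is log canonical, and $t\sigma$ is a non-degenerate logarithmic form in codimension one.
Consequently $t^{-1}\xi_\eta$ is a derivation of $\OO_{\widehat M}$, and its length with respect to $\omega$ is locally bounded.
Now $\|\eta\|^2$ is the average of $|\xi_\eta|^2_\omega$ over the fiber, and $\widehat M\to W$ is proper. This proves (a).

(b) Let $D$ be a prime divisor on the resolution, with coefficient $\kappa>0$ in the pullback of $H$.
Choose $W$ meeting the image of $D$, and rational functions $z_1,\dots,z_n$ that are coordinates at a general point of $D=\{z_1=0\}$. Put $v=z_1\partial_{z_1}$.
Since $(dg/g)(v)\to\ell\kappa\neq0$, part (a) gives $\|v\|\geq c|z_1|^{-\kappa}$ with $c>0$. Thus $e(v)\leq-\kappa$.

On a log canonical pair, a logarithmic form defined in codimension one extends to a log resolution, with logarithmic poles over the non-klt locus \cite[Theorem~1.5]{GKKP}. We apply this to $t\sigma$ on $(\widehat M,\widehat Z)$.
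Near a general point of $D$, adjoin a root of $z_1$ so that $t$ becomes a function on the base. Take a relative normal crossing model of the family that dominates the log resolution.
There $t\sigma$ is a logarithmic form that vanishes on the fibers, and $v$ lifts locally to a logarithmic vector field.
So $\iota_v(t\sigma)$ is a relative logarithmic form, and (H2) gives $\kappa+e(v)\geq0$. Hence $\kappa=-e(v)\in\frac1N\Z$.

(c) Choose coordinates at a general point of $D$ as above. The direct image of the measure $|\sigma^n|^2$ has density proportional to $\|u\|^2$, where $u=\partial_{z_1}\wedge\dots\wedge\partial_{z_n}$.
Put $c_0=1+e(u)$. Then $|z_1|^{-2c}|\sigma^n|^2$ is integrable near the fiber for $c<c_0$, and is not for $c>c_0$.
It is integrable for small $c>0$ because $\sigma^n$ is regular on $\widetilde M$. So $c_0\geq1/N$.
It is not integrable for $c=1/m$ because $\sigma^n$ does not vanish along $E$. So $1/m\geq c_0$.
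\end{proof}

\begin{lem}\label{lem:base}
The divisor $NH$ is Cartier, and $N^{-n}\leq(H^n)\leq2^{n+1}$. There is an integer $m_0$, depending only on $n$, such that $m_0H$ is very ample.
\end{lem}

\begin{proof}
By (P2) we have $K_{\overline M}+Z\sim-n\bar h^*H$. For small rational $\delta>0$ the pair $(\overline M,Z-\delta\bar h^*H)$ is klt.
Ambro's descent theorem \cite[Theorem~0.2]{Amb} then gives a klt pair $(\overline B,\Delta)$ with
$$
 -(K_{\overline B}+\Delta)\sim_\Q(n+\delta)H.
$$
By Takayama's theorem~\cite{Tak}, a resolution of a contractible analytic neighbourhood of a klt point is simply connected.
By Lemma~\ref{lem:estimates}(b), $g^{N/\ell}$ has a holomorphic branch on such a resolution, and it descends by normality.
So $NH$ is Cartier, and $(H^n)\geq N^{-n}$.

By Koll\'ar's effective base point free theorem~\cite{Kol}, a multiple $L$ of $NH$, by a factor depending only on $n$, is base point free.
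Kawamata--Viehweg vanishing gives $H^i(\overline B,jL)=0$ for $i>0$ and $j\geq0$. Hence $(n+1)L$ is very ample by Castelnuovo--Mumford regularity.

For the upper bound we first show that, when $qH$ is Cartier,
\begin{equation}\label{eq:vanishing}
 H^0\big(\overline B_{\reg},(\Omega^1)^{\otimes p}(qH)\big)=0\qquad\text{for }p>q.
\end{equation}
View a non-zero section $u$ as a tensor on $U_0$. By Lemma~\ref{lem:estimates}(a), we have $\|u\|=O(|g|^{(p-q)/\ell})$ locally on $\overline B_{\reg}$.
By (H1), $\log\|u\|$ then extends to a subharmonic function on a general complete intersection curve in $\overline B_{\reg}$.
This function is constant, yet it tends to $-\infty$ along $H$. This contradiction proves~\eqref{eq:vanishing}.

Let $N$ divide $m$, and let $V=H^0(\overline B,mH)$ have dimension $d$. On $\overline B_{\reg}$, filter $V\otimes\OO$ by the kernels of the jet maps.
The $j$th graded piece is a subsheaf of $S^j\Omega^1(mH)$, of some rank $r_j$.
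The product of the determinants of these inclusions is a non-zero section of $(\Omega^1)^{\otimes\sum jr_j}(dmH)$.
By~\eqref{eq:vanishing} we get $\sum jr_j\leq dm$, and so $\sum_{j>2m}r_j\leq d/2$. Therefore
$$
 d\leq2\sum_{j\leq2m}r_j\leq2\binom{2m+n}{n}.
$$
Letting $m\to\infty$ gives $(H^n)\leq2^{n+1}$.
\end{proof}

Thus $\overline B$ is a projective variety of bounded degree, and $B$ is the complement of a hyperplane section. In all families below, $B$ is taken with this affine embedding.

\section{Boundedness of the smooth part via cusp forms}\label{sec:smooth}

We use two standard facts about bounded collections.
\begin{itemize}
\item[(B1)] Bounded pairs consisting of a variety and a subvariety have finitely many homeomorphism types~\cite{Vd}. After stratifying its base, a family of smooth varieties has a simultaneous normal crossing compactification, and is then differentiably locally trivial.
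\item[(B2)] The finite \'etale covers of bounded degree of a bounded collection of smooth varieties are bounded. So are the torsors under a fixed finite group.
\end{itemize}
Indeed, given a simultaneous compactification, the finitely many such covers of the geometric generic fiber specialize to those of every closed fiber.

\begin{lem}\label{lem:cusp}
\begin{itemize}
\item[(a)] One can choose dense open sets $U\subset B_{\reg}$, over which $h$ is smooth, so that the pairs $(B,U)$ are bounded.
\item[(b)] Fix $a$ and $d$. The triples $(B,U,Q)$, where $Q\to U$ is an abelian scheme isogenous to $P^a$ with a polarization of degree $d$, are bounded.
\end{itemize}
\end{lem}

\begin{proof}
First let $Q$ be such an abelian scheme over $U_0$. There are finitely many polarization types of degree $d$, so we fix one. Let $\mathsf A$ be the corresponding coarse moduli space.
By Baily--Borel~\cite{BB}, there are finitely many cusp forms of some weight $w$, without common zero, that embed $\mathsf A$ in a projective space.
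Through the isogeny they pull back to sections $\phi_0,\dots,\phi_s$ of $(\det\E)^{aw}=K_{U_0}^{-aw}$. We may assume $\phi_0\neq0$.

Cusp forms have bounded Petersson norm, so each $\|\phi_i\|$ is bounded on $U_0$.
By Lemma~\ref{lem:estimates}(a), a local generator of $K^{-1}$ on $\overline B_{\reg}$ has norm locally bounded below. Hence the $\phi_i$ extend to regular sections on $\overline B_{\reg}$.
With $L=m_0H$, adjunction on a general curve section bounds the degree of their divisors:
$$
 -aw\,(K_{\overline B}\cdot L^{n-1})\leq aw\big(2+(n-1)(L^n)\big).
$$
So the graphs of the functions $\phi_i/\phi_0$ in $\overline B\times\PP^1$ have bounded degree, and the moduli maps to $\mathsf A$ are bounded.

(a) By Zarhin's trick~\cite{Zar}, $Q=P^4\times(P^\vee)^4$ has a principal polarization. For this $Q$ put $U=B_{\reg}\setminus\{\phi_0=0\}$. The pairs $(B,U)$ are bounded, and we must prove smoothness over a point $b\in U$.

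Let $z_1,\dots,z_n$ be coordinates at $b$. The fields $\xi_{dz_i}$ commute and are tangent to the compact fibers. They generate a holomorphic action of $\C^n$ near $h^{-1}(b)$.
For $b'\in U_0$ near $b$, let $\Lambda_{b'}\subset\C^n$ be the period lattice of the fiber.
Since $\phi_0(b)\neq0$ and $\|\phi_0\|$ is bounded, $\|dz_1\wedge\dots\wedge dz_n\|$ is bounded below. All smooth fibers have the same volume, so the Euclidean covolume of $\Lambda_{b'}$ is bounded above.

The non-zero vectors of $\Lambda_{b'}$ also have length bounded below. To see this, cover $h^{-1}(b)$ by finitely many charts embedded in Euclidean spaces, and extend the fields $\xi_{dz_i}$ to these spaces.
For small $\gamma\in\C^n$, each trajectory of $\sum\gamma_i\xi_{dz_i}$ stays in one chart for unit time, and the field has Lipschitz constant $O(|\gamma|)$.
A non-constant trajectory of period $1$ needs a Lipschitz constant of at least $2\pi$, by~\cite{Yor}.

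By Minkowski's second theorem, there is therefore a ball $\Sigma\subset\C^n$ that maps onto every $\C^n/\Lambda_{b'}$.
If $o_x:\C^n\to M$ is the orbit map of $x$, this gives
$$
 \int_\Sigma o_x^*\omega^n\geq\int_F\omega^n>0
$$
for $x$ in the nearby smooth fibers $F$. By continuity the same lower bound holds for all $x\in h^{-1}(b)$.
So the fields $\xi_{dz_i}$ are independent at each such $x$. Choose functions $y_j$ with $\xi_{dz_i}(y_j)=\delta_{ij}$ at $x$.
The matrix of Poisson brackets of the $2n$ functions $z_i,y_j$ is then invertible at $x$.
Their flows define an immersion $(\C^{2n},0)\to(M,x)$, which is an isomorphism because $M$ is normal. Thus $M$ is smooth at $x$ and the $dz_i$ are independent there.

(b) We may now take $U_0=U$. Write the moduli stack as $[\mathsf A'/\Phi]$, where $\mathsf A'$ is the fine moduli space with a suitable level structure and $\Phi$ is finite.
Then $Q$ is given by a $\Phi$-torsor $U'\to U$ and an equivariant lift $U'\to\mathsf A'$ of the moduli map.
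The torsors are bounded by (B2). The graph of the lift is a union of irreducible components of $U'\times_{\mathsf A}\mathsf A'$, so the lifts are bounded too.
\end{proof}

Put $M_U=h^{-1}(U)$, and let $\Gamma$ be the local system on $U$ of the groups $H_1(F,\Z)$.

\begin{lem}\label{lem:torsor}
For the systems that satisfy~\eqref{eq:star}, the diagrams $M_U\to U\subset B$ are bounded.
Moreover $H^0(U,\Gamma)=0$, and the torsion subgroup of $P(U)$ has bounded order.
\end{lem}

\begin{proof}
\emph{Monodromy.} For each prime divisor $D\subset B$ disjoint from $U$, let $S^1_D\subset U$ be a small meridian at a general point of $D$.
Apply Lemma~\ref{lem:cusp}(b) and (B1) to Zarhin's abelian scheme. Up to homeomorphism, there are finitely many possibilities for $U$ together with the classes of these meridians and the local system $\Gamma_\Q^{\oplus8}$.
The system $\Gamma_\Q$ is semisimple~\cite{Del}, so it is determined by $\Gamma_\Q^{\oplus8}$. By the Jordan--Zassenhaus theorem it contains finitely many invariant lattices up to isomorphism.
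Hence there are finitely many topological data $(U,\{S^1_D\},\Gamma)$. Any integer that depends only on these data is bounded in terms of $n$.

By the global invariant cycle theorem~\cite{Del}, $H^i(\widetilde M,\Q)$ maps onto $H^0(U,\bigwedge^i\Gamma_\Q^\vee)$.
For $i=1$, condition~\eqref{eq:star} gives $H^0(U,\Gamma)=0$. Then $P(U)_{\tors}=H^0(U,\Gamma\otimes\Q/\Z)=H^1(U,\Gamma)_{\tors}$ has bounded order.

\emph{Polarization.} For $i=2$ we find that every invariant alternating form on $\Gamma$ has type $(1,1)$.
Among the real non-degenerate invariant forms, the positive ones therefore make up a connected component.
There are finitely many components, and each is an open cone, so we can fix an integral form in each.
Thus $P$ has a polarization of bounded degree, and $(B,U,P)$ is bounded by Lemma~\ref{lem:cusp}(b).

\emph{The torsor.} Let $\tau\in H^1_{\text{\'et}}(U,P)$ be the class of $M_U$. It is torsion, because $M_U\to U$ is projective.
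We claim that its order $d$ is bounded. This suffices: the quotient $M_U/P[d]$ is then isomorphic to $P$, so $M_U$ is an \'etale cover of $P$ of degree $d^{2n}$, and (B2) applies.

By the Kummer sequence, $\tau$ is the image of a class $\tilde\tau\in H^1(U,\Gamma\otimes\Q/\Z)$.
Restrict to a formal punctured disc $\Spec\K$, with $\K=\C((z))$, transverse to $D$ at a general point.
By Lemma~\ref{lem:estimates}(c), the torsor has a point over an extension of $\K$ of degree at most $N$. So $N!\,\tau$ vanishes over $\K$.
The $\C[[z]]$-points of the identity component of the N\'eron model form a divisible subgroup of finite index in $P(\K)$.
Hence $P(\K)\otimes\Q/\Z=0$, and $H^1(\K,P_{\tors})\to H^1(\K,P)$ is injective. It follows that $N!\,\tilde\tau$ vanishes on every $S^1_D$.

Consider the restriction map
$$
 \rho:H^1(U,\Gamma)\to\bigoplus_DH^1(S^1_D,\Gamma).
$$
Let $e_1$ and $e_2$ be the exponents of the torsion subgroups of $H^2(U,\Gamma)$ and of $\mathrm{coker}\,\rho$.
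Then $e_1N!\,\tilde\tau$ is the image of some $c\in H^1(U,\Gamma_\Q)$, and $\rho_\Q(c)$ comes from an integral class.
So $e_2c$ is the sum of an integral class and an element of $\ker\rho_\Q$.
The image of $P(U)\otimes\Q$ in $H^1(U,\Gamma_\Q)$ maps to zero in $H^1_{\text{\'et}}(U,P)$.
We will show that this image contains $\ker\rho_\Q$, which gives $e_1e_2N!\,\tau=0$.

Use a polarization to replace $\Gamma_\Q$ by $\Gamma_\Q^\vee$ and $P$ by $P^\vee$.
Remove from $B$ a closed set of codimension at least two to get a smooth $B'\supset U$ in which $B'\setminus U$ is a smooth divisor. With $j:U\to B'$ the inclusion,
$$
 \ker\rho_\Q=H^1(B',j_*\Gamma_\Q^\vee)=IH^1(B,\Gamma_\Q^\vee).
$$
The second equality holds because $IH^1$ is unchanged by removing a set of codimension at least two.
By the decomposition theorem~\cite{BBD} for $\widetilde M\to B$, each element of this group is the image, under the Leray spectral sequence over $U$, of a class in $H^2(\widetilde M,\Q)$ that vanishes on the smooth fibers.
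By~\eqref{eq:star}, a multiple of that class is the Chern class of a line bundle. This bundle defines a section of $\Pic^0(M_U/U)=P^\vee$, whose class in $H^1(U,\Gamma^\vee)$ is, up to sign, the same multiple of the given element.
\end{proof}

\section{Proof of Theorem~\ref{thm:bounded}}\label{sec:bounded}

It remains to recover $M$ from $M_U$. We show that the possible $M$ are fibers of finitely many torus quotients. This needs two lemmas.

\begin{lem}\label{lem:cone}
Let $Y$ be a torsor under an abelian variety $P$ over a field $\K$ of characteristic $0$, with $P(\K)$ finitely generated.
There are effective divisors $D_1,\dots,D_r$ on $Y$ with the following property. For every ample $L$ there is a $\K$-automorphism $\gamma$ of $Y$ with $\gamma^*L\sim_\Q\sum a_jD_j$ and all $a_j\geq0$.
\end{lem}

\begin{proof}
Suppose first that $Y=P$. The ample cone in $\mathrm{NS}(P)_\R$ is the cone of positive Rosati-symmetric elements of $\mathrm{End}_\K(P)_\R$.
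It is homogeneous and self-dual, and the units of $\mathrm{End}_\K(P)$ act on it as an arithmetic group.
By reduction theory \cite[Chapter~II]{AMRT}, it is covered by the translates of a cone spanned by finitely many rational nef classes $\theta_j$. This is the argument of~\cite{PS}, which uses only the algebra with its positive involution.
Represent each $\theta_j$ by a symmetric $\Q$-line bundle. It has an effective multiple.

After an automorphism we have $L=\theta+\varphi_\theta(p)$ in $\Pic(P)_\Q$. Here $\theta=\sum a_j\theta_j$ with $a_j\geq0$, the map $\varphi_\theta:P(\K)_\Q\to P^\vee(\K)_\Q$ is the associated isomorphism, and $p\in P(\K)_\Q$.
Fix points $p_l\in P(\K)$ that are the vertices of a fundamental parallelepiped for $P(\K)$ modulo torsion.
After a translation, $p$ is a convex combination $\sum b_lp_l$. Then $L=\sum a_jb_l\,t_{p_l}^*\theta_j$, where $t_{p_l}$ is translation by $p_l$.

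In general there are $d\geq1$ and a finite map $\nu:Y\to P$ with $\nu(y+p)=\nu(y)+dp$. It identifies the rational Picard groups.
An automorphism $x\mapsto(1+d\beta)x+dp$ of $P$ lifts to the automorphism $y\mapsto y+\beta\nu(y)+p$ of $Y$.
These automorphisms form a subgroup of finite index, so it is enough to add finitely many transforms of the divisors already found.
\end{proof}

\begin{lem}\label{lem:basechange}
Let $\cV\to T$ be a smooth morphism with irreducible fibers onto a smooth affine variety.
Suppose that $R=\OO(\cV)$ is finitely generated and that $\cV\to\Spec R$ is birational. Then $\OO(\cV_t)=R\otimes\C(t)$ for all $t$ in a dense open subset of $T$.
\end{lem}

\begin{proof}
Suppose that the image of $\cV$ misses the generic point of a prime divisor $D\subset\Spec R$.
Choose a rational function $f$ whose only pole is $D$. Choose $u\in R$ that vanishes on the preimage of $D$ in $\cV$ but not on $D$.
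For large $m$ the function $fu^m$ is regular on $\cV$ and has a pole along $D$, which is absurd.

So the inverse of $\cV\to\Spec R$ is an open immersion outside a closed set of codimension at least two.
For general $t$, the fiber of $\Spec R$ is normal and meets this set in codimension at least two. Regular functions on $\cV_t$ therefore extend to that fiber.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
\emph{Step 1: the family.} By Lemma~\ref{lem:torsor}, it suffices to treat the systems for which $M_U\to U\subset B$ is a fiber of one family
$$
 \cY^\circ\to\cU\subset\cB\to T.
$$
By noetherian induction we may assume that $T$ is irreducible and that the points arising from such systems are dense. We may also replace $T$, finitely many times, by a dense open subset of a finite cover.

We can thus assume that $T$ is smooth and affine, that $\cB$ is normal and affine, that $\cU$ is smooth over $T$, and that $\cY^\circ\to\cU$ is a projective torsor under an abelian scheme.
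Choose open embeddings $\cY^\circ\subset\cY\subset\overline\cY$, with $\cY$ projective over $\cB$ and $\overline\cY$ smooth and projective over $T$.
We arrange that both complements in $\overline\cY$ are relative normal crossing divisors whose components have irreducible fibers.

By~\eqref{eq:star}, the fibers $\overline\cY_t$ have $h^{0,1}=h^{0,2}=0$, so $\Pic(\overline\cY_t)_\Q=H^2(\overline\cY_t,\Q)$.
Spread out a basis of the rational Picard group of the geometric generic fiber. We then have
\begin{equation}\label{eq:Pic}
 \Pic(\overline\cY)_\Q/\Pic(T)_\Q\cong\Pic(\overline\cY_t)_\Q\qquad\text{for all }t\in T.
\end{equation}
The same holds after removing any set of boundary components.

If $M$ lies over $t$, then $\sigma^n$ is a regular form on $\cY_t$ without zeros on $\cY_t^\circ$.
There are finitely many possible supports for its divisor. We may therefore restrict to the systems for which this support is $\cN_t$, where $\cN$ is a fixed union of components of $\cY\setminus\cY^\circ$.
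Apply~\eqref{eq:Pic} to one such system and shrink $T$. We get $K_\cY\sim_\Q\cN'$ for an effective divisor $\cN'$ with support $\cN$. Put $\cW=\cY\setminus\cN$.

Every prime divisor of $M$ appears as a divisor on $\cW_t$. Indeed, $\sigma^n$ has order $0$ along it, and has positive order along $\cN_t$ and along every divisor that is exceptional over $\cY_t$.
The birational map $\cW_t\dashrightarrow M$ is defined in codimension one. So for an ample line bundle $L$ on $M$, with pullback $L'$ on $\cW_t$, we have
\begin{equation}\label{eq:Proj}
 M=\Proj\bigoplus_{l\geq0}H^0(\cW_t,lL'),\qquad B=\Spec H^0(\cW_t,\OO).
\end{equation}

\emph{Step 2: a polyhedral cone.} Let $Y$ be the generic fiber of $\cY\to\cB$. Its abelian variety has no constant part, because $H^0(U,\Gamma)=0$.
By the Lang--N\'eron theorem, Lemma~\ref{lem:cone} applies to $Y$.
Let $\cD_1,\dots,\cD_r$ be the following effective divisors on $\cY$:
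\begin{itemize}
\item the closures of the divisors given by Lemma~\ref{lem:cone};
\item one very ample divisor;
\item finitely many vertical divisors whose non-negative combinations give the classes of all vertical divisors in $\Pic(\cW)_\Q/\Pic(T)_\Q$.
\end{itemize}
Here vertical means not dominating $\cB$. The last choice is possible because the space is finite dimensional, and because over the affine variety $\cB$ every vertical divisor is linearly equivalent to an effective vertical one.

Given $M$ and $L$, use~\eqref{eq:Pic} to extend $L|_{M_U}$ to a $\Q$-line bundle on $\cY^\circ$. It is ample on $Y$, so Lemma~\ref{lem:cone} gives an automorphism $\gamma$.
By Weil's extension theorem, $\gamma$ is an automorphism of $\cY^\circ$ over $\cU$. Compose the identification $\cY_t^\circ\cong M_U$ with $\gamma_t$.
This multiplies $\sigma^n$ by the determinant of $\gamma_t$ on the Hodge bundle. That function takes algebraic values, so it is constant, and Step~1 still applies.
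Now $L'$ is a non-negative combination of the first group of divisors plus a vertical class. Replacing $L$ by a multiple, we obtain
\begin{equation}\label{eq:incone}
 L'\sim\sum m_j\cD_j|_{\cW_t}\qquad\text{for some }m\in\Z_{\geq0}^r.
\end{equation}

\emph{Step 3: finite generation.} We claim that the ring
$$
 R=\bigoplus_{m\in\Z_{\geq0}^r}H^0\Big(\cW,\sum m_j\cD_j\Big)
$$
is finitely generated. Let $\pi:\PP\to\cY$ be the bundle of rank one quotients of $\OO\oplus\bigoplus_j\OO(\cD_j)$.
Let $\Theta$ be the sum of its $r+1$ coordinate hyperplanes, so that $K_\PP+\Theta\sim\pi^*K_\cY$.
Let $\Theta_0$ and $\Theta'$ be the divisors of the sections $(1,0,\dots,0)$ and $(1,s_1,\dots,s_r)$ of $\OO(1)$, where $s_j$ defines $\cD_j$.
The divisor $\Theta'$ contains no stratum of $\Theta$. So $(\PP,\Theta+\epsilon\Theta')$ is dlt for small rational $\epsilon>0$, and
\begin{equation}\label{eq:adjoint}
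 K_\PP+\Theta+\epsilon\Theta'\sim_\Q\pi^*\cN'+\epsilon\Theta_0.
\end{equation}
Effective divisors on $Y$ are semiample, so~\eqref{eq:adjoint} is semiample over a dense open subset of $\cB$. All strata of $\Theta$ dominate $\cB$.

Hacon and Xu \cite[Theorem~1.1]{HX} prove that a dlt pair, projective over a normal base, has a relative good minimal model if it has one over an open set whose preimage meets all strata of the reduced boundary.
Hence the section ring of~\eqref{eq:adjoint} is finitely generated.
Let $\cV$ be the complement of the support of $\pi^*\cN'+\epsilon\Theta_0$. Then $R=\OO(\cV)$ is a homogeneous localization of that section ring, which proves the claim.

The map $\cV\to\Spec R$ is birational, since all $\cD_j$ are effective and one is very ample. After shrinking $T$, Lemma~\ref{lem:basechange} applies to every $t$.
By~\eqref{eq:Proj} and~\eqref{eq:incone}, $M\to B$ is then the fiber over $t$ of
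$$
 \Proj\bigoplus_{l\geq0}R_{lm}\to\Spec R_0.
$$
The source is the GIT quotient of $\Spec R$ by $(\C^*)^r$ for the character $m$.
The semistable locus depends only on which subsets of the degrees of a fixed set of generators span a cone containing $m$.
So there are finitely many such quotients, and the collection is bounded. The last assertion of the theorem follows from (B1).
\end{proof}

\section{Proof of Theorems~\ref{thm:char} and~\ref{thm:conical}}\label{sec:proof}

To remove condition~\eqref{eq:star} in the conical case, we split off the cotangent bundle of an abelian variety. We use two results on a projective klt pair $(V,\Delta)$ with $K_V+\Delta\sim_\Q0$.
\begin{itemize}
\item The group $A=\Aut^0(V,\Supp\Delta)$ is an abelian variety. The Albanese map of $V$ is surjective with connected fibers, and the induced map $A\to\mathrm{Alb}(V)$ is an isogeny (Xu~\cite{Xu}; see also~\cite{Amb}).
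\item Some quasi-\'etale cover of $(V,\Delta)$ is a product $(F_2,\Delta_2)\times A_2\times Y$. Here $F_2$ is rationally connected, $A_2$ is an abelian variety, and $Y_{\reg}$ has no non-zero regular $1$-form (Matsumura and Wang \cite[Theorem~1.3]{MW}).
\end{itemize}

\begin{lem}\label{lem:split}
Every conical system has the form $M=(A\times\fa^*\times M')/\Phi$.
Here $A$ is an abelian variety with Lie algebra $\fa$, and $M'$ is a point or a conical system with rationally connected projective models.
The finite group $\Phi$ acts diagonally: by affine maps on $A$, by the duals of their linear parts on $\fa^*$, and by symplectic automorphisms that commute with $\C^*$ on $M'$.
\end{lem}

\begin{proof}
Let $M_1\to M$ be a Galois quasi-\'etale cover with group $\Phi_1$. This group commutes with the lifted $\C^*$-action, so it acts on the compactification $\overline M_1$ of Lemma~\ref{lem:compactification}.
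Add to $Z-\delta\bar h^*H$ the pullback of a general effective $\Q$-divisor $\Q$-linearly equivalent to $(n+\delta)H$, and average over $\Phi_1$.
We obtain an invariant klt boundary $\Delta$ with $K_{\overline M_1}+\Delta\sim_\Q0$ and $Z\subset\Supp\Delta$.
In particular, the irregularity $q$ of $\overline M_1$ is at most $2n$. Choose $M_1$ with $q$ maximal.
Let $\alpha$ be the Albanese map, let $A$ be the group above, and put $F_1=\alpha^{-1}(0)$. The map $A\times F_1\to\overline M_1$ is finite and \'etale.

Consider a cover $F_2\times A_2\times Y\to\overline M_1$ as above. The preimage of $Z$ is pulled back from $F_2$.
Since $Y_{\reg}$ has no $1$-forms and $\sigma$ is closed, $\sigma$ pulls back to the sum of a rational form on $F_2\times A_2$ and a regular form on $Y_{\reg}$.
So $TY$ lies in the kernel of $z^k\sigma$ along $Z$, and $Y$ is a point by (P2).
By maximality, $\dim A_2=q$. A fiber $F_2$ therefore maps onto $F_1$, and $F_1$ is rationally connected.

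The group $A$ is complete. It is thus central in $\Aut^0(\overline M_1)$, and it acts trivially on every finite dimensional space of forms with bounded poles along $Z$.
Hence it preserves $\sigma$ and the primitive $\lambda$ from Lemma~\ref{lem:compactification}.
Define $\mu:M_1\to\fa^*$ by $\langle\mu,v\rangle=\lambda(v)$, so that $d\langle\mu,v\rangle=-\iota_v\sigma$.
View $w\in\fa^*$ as a $1$-form pulled back by $\alpha$. Then $\xi_w(\mu)=w$.
For $w'\in\fa^*$, the regular function $w'(\xi_w)$ has weight $-k$, so it is zero. Thus the fields $\xi_w$ commute and are tangent to the fibers of $\alpha$.

By (P2), these fields lie in the Lie algebra of $\Aut^0(\overline M_1,Z)$. They have non-zero weight, so they generate an algebraic action of the vector group $\fa^*$.
Putting $M'=\{x\in M_1:\alpha(x)=0,\ \mu(x)=0\}$, we get
$$
 F_1\cap M_1\cong\fa^*\times M'.
$$
So $M'$ is normal and $\C^*$-invariant, with rationally connected projective models.
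Its tangent space is the $\sigma$-orthogonal complement of the symplectic subspace spanned by $\fa$ and the $\xi_w$.
The product $A\times\fa^*\times M'$ is an \'etale cover of $M_1$, hence a conical system, with ring of functions $\C[\fa^*]\otimes\OO(M')$. It follows that $M'$ is conical of rank $n-q$.

Finally, $\Phi_1$ normalizes $A$, and $A\rtimes\Phi_1$ acts transitively on the Albanese variety. Let $\Phi$ be the stabilizer of $0$.
It is finite and acts diagonally on $\fa^*\times M'$, and $M_1=(A\rtimes\Phi_1)\times^\Phi(\fa^*\times M')$. Dividing by $\Phi_1$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conical}]
Write $M$ as in Lemma~\ref{lem:split}, and let $\Phi'$ be the image of $\Phi$ in $\Aut(M')$.
We first show that the pairs $(M',\Phi')$ have finitely many equivariant homeomorphism types. We may assume that $M'$ is not a point.
Both $M'$ and $M''=M'/\Phi'$ are conical and satisfy~\eqref{eq:star}, by Lemma~\ref{lem:compactification}.

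Let $B'$ be the base of $M'$. By~\eqref{eq:volume}, the order of the image of $\Phi'$ in $\Aut(B')$ is the ratio of the top self-intersections of $H$ for $M'$ and $M''$. It is bounded by Lemma~\ref{lem:base}.
An element of the kernel preserves all the fields $\xi_{df}$, so it is the translation by a torsion section. The order of the kernel is thus bounded by Lemma~\ref{lem:torsor}. Hence $|\Phi'|$ is bounded.

The group $\Phi'$ preserves $\sigma$, so it acts freely in codimension one. By purity, $M'\to M''$ is \'etale over $M''_{\reg}$.
By Theorem~\ref{thm:bounded} and (B1), the pairs $(M'',M''_{\reg})$ have finitely many homeomorphism types, and each $M''_{\reg}$ has finitely many covers of bounded degree.
Such a cover determines $M'$ and the action of $\Phi'$ topologically. Indeed, since $M'$ is normal, its points over $x\in M''$ correspond to the components of the cover over the smooth part of a small neighbourhood of $x$. This proves the claim.

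Let $\Pi\subset\mathrm{Aff}(\fa)\times\Phi'$ be the group of all lifts to $\fa\times M'$ of the transformations of $A\times M'$ given by $\Phi$. As a topological space,
$$
 M=(T^*\R^{2q}\times M')/\Pi,\qquad q\leq n.
$$
The projection $\Pi_0\subset\mathrm{Aff}(\R^{2q})$ of $\Pi$ is a crystallographic group. By Bieberbach's theorems there are finitely many of these up to affine conjugacy.
The group $\Pi$ has index at most $|\Phi'|$ in the finitely generated group $\Pi_0\times\Phi'$, which leaves finitely many possibilities for it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:char}]
The Betti normalization of a Hodge subvariety of dimension $2n$ is homeomorphic to its Dolbeault normalization.
By Lemma~\ref{lem:Hodge}, the latter is a conical integrable system of rank $n$. Now apply Theorem~\ref{thm:conical}.
\end{proof}

\section{Discussion of the hypotheses and of some consequences}

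Intersection cohomology is a topological invariant and is unchanged by normalization.
Theorem~\ref{thm:char} therefore gives a restriction on fundamental groups of projective manifolds: the intersection Betti numbers of any component of any of their character varieties are bounded by a function of its dimension alone.
Likewise, Theorem~\ref{thm:bounded} and (B1) show that the smooth systems it covers have finitely many boundary manifolds at infinity in each rank.
In rank one these include the torus bundles described by plumbing graphs in~\cite{NS}.

Some condition at infinity is needed for topological finiteness. For every $m\geq1$, the complement of a fiber in an elliptic surface $E(m)\to\PP^1$ is an integrable system of rank one, and the Betti numbers of these surfaces are unbounded.

Condition~\eqref{eq:star} says in particular that the mixed Hodge structure on $H^2(\widetilde M)$ is pure. This is the property that distinguishes the Dolbeault from the Betti structure in the last section of~\cite{NS}.
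The condition cannot be dropped from Theorem~\ref{thm:bounded}, since the cotangent bundles of abelian surfaces are conical and do not form a bounded collection. This is why Theorems~\ref{thm:char} and~\ref{thm:conical} are stated for homeomorphism types.

The proof gives no explicit value for the length of the list in Theorem~\ref{thm:char}.
It also leaves open whether the normalized Betti components of a given dimension are bounded as affine varieties, and whether every wild Hitchin system is of Painlev\'e type.

\end{document}
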